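# The homotopy type of spaces of locally convex curves with arbitrary monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal P_M$ be the space of locally convex curves in $\mathbb S^n$ with monodromy conjugate to $M$, taken up to projective transformations. Its components are the symplectic leaves of the second Gel'fand–Dikii bracket. Its homotopy type was found for closed curves by Saldanha ($n=2$) and by Alves, Goulart and Saldanha ($n=3$). We prove that, for every $n\ge2$ and every $M$, the space $\mathcal P_M$ is weakly homotopy equivalent to an explicit space of holomorphic discs of complex symmetric matrices. We use this model to build the homology of $\mathcal P_M$ from that of a loop space and of varieties of Hessenberg matrices. For generic $M$ we obtain a closed formula with integer coefficients.

## 1. Introduction

Fix $n\ge2$ and put $N=n+1$. A smooth curve $\gamma:\mathbb R\to\mathbb S^n$ is *locally convex* when $\det(\gamma,\gamma',\dots,\gamma^{(n)})>0$. Multiply $\gamma$ by a positive function so that this determinant equals $1$. Its coordinates then form a basis of solutions of a unique equation
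$$\gamma^{(N)}+a_{N-2}\gamma^{(N-2)}+\dots+a_0\gamma=0. \tag{1}$$
The coefficients are $2\pi$-periodic exactly when $\gamma(x+2\pi)=M\gamma(x)$ for some $M\in SL_N(\mathbb R)$, the *monodromy*. Let $\mathcal P_M$ be the space of smooth periodic equations (1) whose monodromy is similar to $M$.

For $n=2$ and $M=I$, Little [Li] found three components. Saldanha [Sa] proved that the two non-contractible ones are homotopy equivalent to $\Omega\mathbb S^3\vee\mathbb S^2\vee\mathbb S^6\vee\cdots$ and $\Omega\mathbb S^3\vee\mathbb S^4\vee\mathbb S^8\vee\cdots$. Here we treat all $n$ and all $M$.

Let $Q$ be the bilinear form on $\mathbb C^N$ with $Q(e_i,e_j)=\delta_{i+j,N+1}$. Let $K$ be its complex orthogonal group, $\mathfrak k$ the Lie algebra of $K$, and $\mathfrak p$ the space of traceless $Q$-symmetric matrices. Choose commuting $u\in K$ and $R\in\mathfrak p$ such that $u$ is diagonalizable with eigenvalues of modulus $1$, $R$ has real eigenvalues, and $ue^R$ is similar to $M$. Such a pair exists and is unique up to conjugation by $K$ (Section 3).

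A *disc* is a pair $(\varphi,v)$ of the following kind. First, $\varphi$ is a $\mathfrak p$-valued function on the closed upper half-plane with
$$\varphi(w)=R+\sum_{s>0}\varphi_se^{isw},\qquad \sum|\varphi_s|<\infty,\qquad \varphi(w+2\pi)=u\varphi(w)u^{-1}. \tag{2}$$
Second, $v:\mathbb R\to\mathbb C^N$ is continuous and
$$v(x+2\pi)=uv(x),\qquad Q(\varphi(x)^jv(x),v(x))=\delta_{jn}\quad(0\le j\le n). \tag{3}$$
Let $\mathcal G$ be the group of $K$-valued series of the kind (2), with any constant term which commutes with $R$. It acts freely on discs by $g(\varphi,v)=(g\varphi g^{-1},gv)$. Let $\mathcal H_M$ be the quotient.

**Theorem 1.** *For every $n\ge2$ and every $M\in SL_{n+1}(\mathbb R)$, the spaces $\mathcal P_M$ and $\mathcal H_M$ are weakly homotopy equivalent.*

The complex geometry of $\mathcal H_M$ makes computations possible. Let $\mathcal S_M$ be the space of all smooth periodic systems $\Gamma'=\Gamma A$, with $A$ real and traceless, whose monodromy is similar to $M$. This is a loop space divided by the centralizer of $M$, and it is the answer that an h-principle would predict. We describe the difference between $\mathcal P_M$ and $\mathcal S_M$.

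An *exponent* is a real vector $\nu=(\nu_1\le\dots\le\nu_N)$ with $\nu_i+\nu_{N+1-i}=0$ such that $u_\nu=\operatorname{diag}(e^{2\pi i\nu_j})$ is similar to $u$. Let $V_\nu$ be the affine space of those $X\in\mathfrak p$ which commute with $u_\nu$, are *Hessenberg* ($X_{ij}=0$ for $i>j+1$), and have $X_{i+1,i}=1$ whenever $\nu_i=\nu_{i+1}$. Define
$$Z_\nu=\{X\in V_\nu:\ (u_\nu,X)\text{ is similar to }(u,R)\},$$
$$c(\nu)=\sum_{2i\ge N+3}\lfloor2\nu_i\rfloor-\sum_{i<j,\ i+j=N+2}\lfloor\nu_i+\nu_j\rfloor,\qquad d(\nu)=c(\nu)+\dim V_\nu-\kappa .$$
Here $\kappa$ is the codimension, in the centralizer $\mathfrak p^u$, of the orbit of $R$ under the centralizer $K^u$. Dimensions of complex spaces are complex, and homology has integer coefficients.

**Theorem 2.** *There are an enumeration $\nu^0,\nu^1,\dots$ of the exponents, open sets $\mathcal H_M=O_0\supset O_1\supset\cdots$, and a map $\Theta$ from $\mathcal H_M$ to a space weakly equivalent to $\mathcal S_M$, such that:*

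*(a) for each $\ell$, the map $\Theta|_{O_j}$ is $\ell$-connected for all large $j$;*

*(b) $H_\ell(O_j,O_{j+1})\cong H_c^{2d(\nu^j)-\ell}(Z_{\nu^j})$ for all $j$ and $\ell$.*

Thus $H_*(\mathcal S_M)$ and the groups in (b) form the first page of a spectral sequence converging to $H_*(\mathcal P_M)$. As a check, take $M=\pm I$. Then $Z_\nu$ is a point if the $\nu_i$ are distinct and is empty otherwise. For $n=2$ we have $d(-l,0,l)=l-1$, in agreement with the spheres of [Sa]. For $n=3$ we have $d(-b,-a,a,b)=a+b-2$, in agreement with [AGS].

Call $M$ *generic* if its eigenvalues are simple, two of them have the same modulus only when they are conjugate, and the non-real ones have distinct arguments. Such matrices form an open dense set. Let $2\mu$ be the number of non-real eigenvalues. Call an exponent *admissible* if $2\nu_i\notin\mathbb Z$ for $i\le\mu$ and $\nu_{i+1}-\nu_i\in\mathbb Z$ for $\mu<i<N-\mu$. Let $b(\nu)$ be the number of indices $i$ with $\mu<i\le N/2$ and $\nu_i<\nu_{i+1}$.

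**Theorem 3.** *For generic $M$,*
$$H_\ell(\mathcal P_M)\cong H_\ell(\mathcal S_M)\oplus\bigoplus_{\nu\ \mathrm{admissible}}H_{\ell-2c(\nu)}\big((\mathbb S^1)^{b(\nu)}\big).$$

**Corollary 1.1.** *If $n$ is even and $M$ has distinct positive eigenvalues, the rational Poincaré series of $\mathcal P_M$ is*
$$3\prod_{j=1}^{n/2}\frac{1+t^{4j-1}}{1-t^{4j-2}},$$
*which is three times that of the free loop space of $\operatorname{Spin}_{n+1}$.*

Khesin and Ovsienko [KO] identified the components of the spaces $\mathcal P_M$ with the Gel'fand–Dikii leaves. These were counted by Khesin and B. Shapiro [KS] for $n=2$, and by M. Shapiro [Sh] for closed curves. For $n\ge4$, Saldanha and B. Shapiro [SS] and Goulart and Saldanha [GS] determined the homotopy type of spaces of curves with most prescribed end frames. Their results leave out closed curves.

Our method comes from the theory of harmonic bundles of Hitchin, Donaldson, Corlette and Simpson. Theorem 1 is an infinite dimensional relative of the Kostant–Sekiguchi correspondence, as explained by Kronheimer [Kr] and Vergne [V]. Our boundary condition is a version of the Nahm pole, whose relation with differential operators appears in [GW] and [HM]. We solve the boundary value problem by barriers, following Li and Tam [LT]. Related results for the Hitchin section and for positive curves are due to Li and Mochizuki [LM] and to Riestenberg and Smillie [RS]. The shape of Theorem 2 is modelled on the division into multiconvex and complicated curves in [Sa].

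Sections 2 and 3 set up the two spaces. Section 4 discusses harmonic metrics on a punctured disc. Section 5 shows that one boundary condition for such a metric can be read either as a locally convex curve or as the vector $v$. Theorem 1 follows in Section 6. In Section 7 we approximate $\mathcal H_M$ by finite dimensional spaces. Sections 8 and 9 prove items (b) and (a) of Theorem 2, and Section 10 deals with generic monodromy.

## 2. Topology of $\mathcal P_M$

We need curves of low regularity. Let $G\subset GL_N(\mathbb R)$ be the group of matrices of determinant $\pm1$. Let $B\subset G$ be the upper triangular subgroup with positive diagonal, and let $o$ be the base point of $G/B$.

Let $\mathcal A_M$ be the set of periodic traceless real Hessenberg functions $A$ of Hölder class $C^{1/2}$, with positive subdiagonal, such that $\Gamma'=\Gamma A$ has monodromy similar to $M$. Each $A$ gives a curve of flags $F=\Gamma o:\mathbb R\to G/B$, defined up to the action of $G$. Let $\mathcal C_M$ be the set of these classes of curves.

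Parameter spaces will be compact polyhedra. A *family* in $\mathcal A_M$ is a map which is continuous in $C^0$ and bounded in $C^{1/2}$. A family in $\mathcal C_M$ is given locally by families in $\mathcal A_M$, whose curves are related on overlaps by continuous maps to $G$. Families over simplices form a Kan complex, which defines the weak homotopy type of these sets.

**Lemma 2.1.** *The natural map $\mathcal P_M\to\mathcal C_M$ is a weak homotopy equivalence.*

**Proof:** The functions $A$ giving one curve form a free orbit of the contractible group of periodic $B$-valued gauge transformations of class $C^{3/2}$. Local lifts of a family can be patched, since $B$ is diffeomorphic to a vector space. Hence $\mathcal A_M\to\mathcal C_M$ is an equivalence. In the smooth case each orbit contains exactly one companion matrix. It therefore suffices to smooth families in $\mathcal A_M$.

The monodromy is a submersion already for upper triangular variations of $A$. Otherwise some traceless $X\neq0$ would be orthogonal, for the trace form, to all the integrals $\int\Gamma\,\delta A\,\Gamma^{-1}$. Then $\xi=\Gamma^{-1}X\Gamma$ would be strictly upper triangular. Since $\xi'=[\xi,A]$, its first nonzero superdiagonal would commute with the subdiagonal part of $A$, which is impossible.

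Now mollify the family. By the implicit function theorem, the monodromy can be restored by a small combination of finitely many smooth upper triangular functions. This is a homotopy of families, and it keeps smooth families smooth. ∎

## 3. Symmetric matrices

Let $f$ be the shift $fe_i=e_{i+1}$, and let $\rho=\operatorname{diag}(-n/2,\dots,n/2)$. We use the same letters in other dimensions. By the real Jordan form, $M$ is similar to $ue^R$, where
$$\mathbb R^N=\bigoplus_j\mathbb R^{l_j}\otimes U_j,\qquad u=\bigoplus_j 1\otimes u_j,\qquad R=\bigoplus_j(r_j+f)\otimes1. \tag{4}$$
Here $U_j$ is Euclidean, $u_j$ is orthogonal, $r_j$ is real and the pairs $(l_j,r_j)$ are distinct. The form $\bigoplus Q\otimes\langle\,,\rangle$ makes $u$ orthogonal and $R$ symmetric, so the pair $(u,R)$ of the introduction exists. If $g$ conjugates it to another such pair, then $g^{\top}g$ (transposition for $Q$) commutes with $u$ and $R$. Dividing $g$ by a polynomial square root of $g^\top g$ puts it in $K$. This proves uniqueness. In the coordinates (4), put $H=\bigoplus\rho\otimes1$.

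Write $\mathfrak k_j$ and $\mathfrak p_j$ for the matrices supported on the $j$-th superdiagonal, so that $f\in\mathfrak p_{-1}$. Let $f_+\in\mathfrak p_1$ complete $f$ to an $\mathfrak{sl}_2$-triple. The Kostant–Rallis slice [KR] is
$$S=f+\operatorname{span}(f_+,f_+^2,\dots,f_+^n).$$
The operator $\operatorname{ad}f$ is injective on $\mathfrak k$, and
$$\mathfrak p_j=[f,\mathfrak k_{j+1}]\quad(j\le0),\qquad \mathfrak p_j=[f,\mathfrak k_{j+1}]\oplus\mathbb Cf_+^j\quad(1\le j\le n). \tag{5}$$
Induction on the degree gives three consequences. The map $K\times S\to\mathfrak p$, $(k,X)\mapsto kXk^{-1}$, is *étale*, that is, a local biholomorphism. Each Hessenberg element of $\mathfrak p$ with subdiagonal $f$ is carried into $S$ by a unique upper unipotent element of $K$. The functions $\operatorname{tr}X^j$, $2\le j\le N$, are coordinates on $S$.

If $v$ satisfies (3), the Gram matrix of $v,\varphi v,\dots,\varphi^nv$ is antitriangular with ones on the antidiagonal. Hence $v$ is the first column of a unique $k\in K$ with $k^{-1}\varphi k\in S$. Conversely, the first column of any such $k$ satisfies the equations in (3). We call $k$ a *Kostant frame*, and write discs as $(\varphi,k)$.

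By the étale property, $\varphi$ is a local coordinate on the space of discs, and $k$ extends holomorphically to a strip above the real axis. By the Wiener–Lévy theorem, $k$ belongs to the manifold $\Lambda$ of maps $\mathbb R\to K$ with absolutely convergent Fourier series and $k(x+2\pi)=uk(x)$. The projection $\Lambda\to\mathcal F=\mathcal G\backslash\Lambda$ is a principal bundle. Thus $\mathcal H=\mathcal H_M$ is a complex Banach manifold, with a map
$$\Theta:\mathcal H\to\mathcal F,\qquad(\varphi,k)\mapsto k .$$

**Lemma 3.1.** *The spaces $\mathcal F$ and $\mathcal S_M$ are weakly homotopy equivalent.*

**Proof:** Let $L$ be the product of the centralizers of the $u_j$ in $O(U_j)$. It is a maximal compact subgroup both of the centralizer of $(u,R)$ in $K$ and of the centralizer of $M$ in $G$.

The group $\mathcal G$ retracts onto the first centralizer by $g(w+it)$, $t\to\infty$. The space $\mathcal S_M$ is the quotient, by the second centralizer, of the space of smooth maps $\Gamma:\mathbb R\to G$ with $\Gamma(x+2\pi)=M\Gamma(x)$. Replace $\Gamma$ by $e^{-xR/2\pi}\Gamma$ and use polar decomposition. Both spaces become the homotopy quotient by $L$ of the space of maps $k:\mathbb R\to O_N$ with $k(x+2\pi)=uk(x)$. ∎

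## 4. Harmonic metrics

Put $w=x+iy$, $z=e^{iw}$ and $\Sigma=\{y>0\}/2\pi\mathbb Z$. We call $y=0$ the *boundary* and $z=0$ the *puncture*. All metrics have determinant $1$.

A Euclidean metric $h$ on a flat $G$-bundle splits the flat connection as $\nabla+\varphi\,dw+\bar\varphi\,d\bar w$, with $\nabla$ orthogonal and $\varphi$ symmetric. The complexified bundle $E$ carries the holomorphic structure $\nabla^{0,1}$ and the bilinear extension $Q$ of $h$. The associated map to $G/O_N$ is harmonic exactly when the *Higgs field* $\varphi$ is holomorphic. Flatness then reads
$$F_\nabla+[\varphi,\varphi^*]\,dw\wedge d\bar w=0. \tag{6}$$
Conversely, consider a holomorphic triple $(E,Q,\varphi)$ with a Hermitian metric which solves (6) and makes $Q:E\to E^*$ an isometry. It defines a real flat bundle with a harmonic metric [Hi], [Si1]. Either structure is called a *harmonic bundle*.

We use standard interior regularity in the following form. Harmonic metrics which are bounded in flat frames, or in holomorphic frames with $\varphi$ bounded, are bounded in every $C^l$ on smaller domains. If two such metrics, and in the second case their Higgs fields, are $\epsilon$-close in $C^0$, then they are $O(\epsilon)$-close in $C^l$ there.

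For an arbitrary metric, let $\mathcal E(h)$ be the tension field in the flat case, and the left side of (6) in the holomorphic case. We measure it with $dx^2+dy^2$.

**Lemma 4.1.** *Fix a flat bundle or a triple $(E,Q,\varphi)$ on $\Sigma$. Let $h_1$ be a metric, compatible with $Q$ in the second case, with $\mathcal E(h_1)=O(y^{-3/2})$ at the boundary and $O(y^{-2})$ at the puncture.*

*(a) There is a harmonic metric whose distance from $h_1$ is $O(\sqrt y)$ at the boundary and $O(\log y)$ at the puncture.*

*(b) Two harmonic metrics coincide if their distance tends to $0$ at the boundary and is $o(y)$ at the puncture.*

*(c) For continuous families with uniform constants, the bounds in (a) are uniform and the solution is continuous in $C^\infty_{\rm loc}$.*

**Proof:** There is a function $\delta(h,h')\ge0$, comparable to the distance, such that
$$\Delta\delta\ge-C(|\mathcal E(h)|+|\mathcal E(h')|).$$
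In the flat case take the distance itself, which is convex on $(G/O_N)^2$. In the holomorphic case take the logarithm of the largest eigenvalue of $h^{-1}h'$. Indeed, the inequality holds for $\log\operatorname{tr}(h^{-1}h')$, with operator norms on the right [Si1, Lemma 3.1]. Apply it to $j$-th symmetric powers, divide by $j$ and let $j\to\infty$.

On a compact annulus the Dirichlet problem has a unique solution: see [Ha], [Co] for the flat case and [D] for the holomorphic case. Uniqueness preserves the determinant and compatibility with $Q$. Solve this problem on an exhaustion of $\Sigma$, with boundary values $h_1$. By the maximum principle, the solutions satisfy
$$\delta(h_1,h)\le C\int_0^\infty\min(y,t)\min(t^{-3/2},t^{-2})\,dt .$$
A subsequence converges, which proves (a). In (b), $\delta$ is subharmonic and hence at most $\epsilon y$ for every $\epsilon>0$. Item (c) follows from compactness and uniqueness. ∎

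A section over the half-plane has *multiplier* $a\in\mathbb R/\mathbb Z$ if translation by $2\pi$ multiplies it by $e^{2\pi ia}$. A section is *moderate* if its norm is $O(e^{\epsilon y})$ on vertical strips for every $\epsilon>0$. We quote Simpson's local theory in these terms [Si2, Synopsis and §§2–7]. The uniformity in (c) is made explicit in [Mo1, §7.1] and [Mo2, §7.1].

**Proposition 4.2** (Simpson). *Consider a harmonic bundle for which the eigenvalues of $\varphi$ are bounded near the puncture.*

*(a) Near the puncture, $\varphi$ is bounded and $E$ has a holomorphic frame of sections with multipliers, such that the frame and its dual are moderate. Let $u'$ be the diagonal matrix of the factors $e^{2\pi ia}$, and let $R'$ be the limit of the matrix of $\varphi$.*

*(b) All flat sections are moderate if and only if $R'$ has real eigenvalues. In that case the monodromy is similar to $u'\exp(c_0R')$, where $c_0\ne0$ is a universal real constant.*

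*(c) For $y\ge y_1$ we have $|F_\nabla|\le Cy^{-2}$. The constants $C$ and $y_1$ depend only on $N$, on the eigenvalues of $R'$ and on a bound for those of $\varphi$ on $\{y\ge1\}$.*

Item (b) includes the equality of the sizes of Jordan blocks. Transposition for $Q$ shows that it does not matter whether $u'$ or its inverse is used.

Call a harmonic bundle *regular* if the eigenvalues of $\varphi$ are bounded near the puncture, flat sections are moderate, and the monodromy is similar to $M$. A *good frame* is a moderate holomorphic trivialization in which $Q$ is standard, translation by $2\pi$ acts through $u$, and $\varphi\to R/c_0$. Multiplying $\varphi$ and $v$ by constants identifies the discs for $R$ with those for $R/c_0$. We make this identification until the end of Section 6.

**Lemma 4.3.** *Let $E_p$ be a family of regular harmonic bundles, continuous in $C^\infty_{\rm loc}$, and let $t>0$. Locally in $p$ there is a continuous family of good frames on $\{y>2t\}$. In these frames $\varphi$ depends continuously on $p$, uniformly on $\{y\ge3t\}$.*

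**Proof:** First fix $p$. The Gram matrix $T$ of the frame in 4.2(a) is holomorphic and moderate, and so is its inverse. Hence $T$ has an invertible limit $T_\infty$. Multiply the frame by $(T_\infty^{-1}T)^{-1/2}$ and by a suitable constant matrix. By 4.2(b) and Section 3 this gives a good frame near the puncture. Holomorphic $K$-bundles on a disc are trivial, and a trivialization can be prescribed to any finite order at the centre. After removing the multipliers by powers of $z$ and restoring them, we obtain a good frame on all of $\Sigma$.

Now let $p$ vary. The maximum principle for $\operatorname{tr}\varphi^j$ and 4.2(c) give $|F_\nabla|\le Cy^{-2}$ on $\{y\ge t\}$, uniformly in $p$. Enlarging $C$, the function $\log|s|-C\log y$ is subharmonic for every holomorphic section $s$. Thus, if $s$ is moderate and has a multiplier, $y^{-2C}|s|^2$ is bounded by the Poisson integral of its values on $y=t$.

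Identify the nearby Euclidean bundles around this circle. In the Hilbert space of $L^2$ sections over it with multiplier $a$, let $W_a(p)$ be the closure of the boundary values of moderate holomorphic sections. Suppose that $p_i\to p$ and that $s_i\in W_a(p_i)$ converge weakly. By the bound just obtained, a subsequence of the extensions converges inside to a moderate holomorphic section of Hardy class. Integrating $\bar\partial s_i=0$ against test sections shows that its boundary value is the weak limit. So the weak limit lies in $W_a(p)$.

In a good frame, $W_a(p)$ consists of the series with frequencies $\ge0$. Its annihilator for $\int Q$ consists of the series with frequencies $>0$. It therefore equals $e^{i\epsilon x}W_{-a-\epsilon}(p)$, for a small $\epsilon>0$ depending only on $a$ and $u$. The orthogonal complement of $W_a(p)$ is the complex conjugate of this annihilator, so the complements are also preserved under weak limits. It follows that the orthogonal projections onto $W_a(p)$ are weakly continuous in $p$, and hence strongly continuous.

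Take $u$ diagonal and project the members of a good frame at $p_0$. The resulting sections depend continuously on $p$. Their Gram matrix is bounded and holomorphic, so by the maximum principle it is uniformly close to the standard one on $\{y\ge2t\}$. Correct it by a square root as before. The functions $Q(\varphi s_i,s_j)$ are likewise continuous in $p$, uniformly up to the puncture. The limit of $\varphi$ stays in one orbit of $K^u$, by 4.2(b). A local section of the orbit map makes it equal to $R/c_0$. ∎

## 5. The boundary

The identity map of the hyperbolic plane defines a harmonic bundle of rank two. Its $n$-th symmetric power is the *model bundle*. In a flat trivialization it has the orthonormal frame
$$g_0(w)=e^{xf_0}y^\rho,\qquad f_0e_i=\sqrt{i(N-i)}\,e_{i+1}.$$
It also has a holomorphic frame, invariant under translations in $x$, in which $Q$ is standard, $\varphi=f$, and the metric is $h_0=\operatorname{diag}(c_iy^{-2\rho_i})$ with constants $c_i>0$.

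In this section, distances in the half-plane are hyperbolic. A *pole* is a continuous map $g:\{0<y\le y_0\}\to G$ which satisfies $g(w+2\pi)=M'g(w)$, with $M'$ similar to $M$, and
$$g(w)^{-1}g(w')=g_0(w)^{-1}g_0(w')+O(\sqrt y)\qquad\text{for }\operatorname{dist}(w,w')\le1. \tag{7}$$
The same estimate then holds at any bounded distance. Two poles are *equivalent* if $g^{-1}g'=1+O(\sqrt y)$. Families of poles are continuous, with uniform constants and uniform $y_0$.

**Lemma 5.1.** *Equivalence classes of poles, modulo $G$, correspond bijectively to elements of $\mathcal C_M$. The correspondence preserves families in both directions.*

**Proof:** Given $A\in\mathcal A_M$, let $t(x)\in B$ be the diagonal matrix for which $t^{-1}At$ has subdiagonal $f_0$. Put $g=\Gamma ty^\rho$. As a function of $s$, the matrix
$$y^{-\rho}t(x)^{-1}\Gamma(x)^{-1}\Gamma(x+ys)\,t(x)y^\rho$$
has logarithmic derivative $f_0+O(\sqrt y)$. Since $t\in C^{1/2}$, this gives (7). A gauge transformation changes $\Gamma t$ by an upper unipotent factor, and so changes $g$ by a factor $1+O(y)$.

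Conversely, let $g$ be a pole. Take $y_0$ small and put $y_l=2^{-l}y_0$. Then
$$g(x,y_{l+1})=g(x,y_l)\,2^{-\rho}\,(1+O(\sqrt{y_l})).$$
The map $2^{-\rho}$ fixes $o$, and contracts the chart of lower unipotent matrices by the factor $1/2$. Hence $g(x,y_l)o$ converges, locally uniformly, to a point $F(x)$ with $g(x,y_l)^{-1}F(x)=o+O(\sqrt{y_l})$. Passing to an equivalent pole, we may assume $g(x,y)o=F(x)$.

Now $g(x,y_0)^{-1}g(x,y_l)y_l^{-\rho}$ lies in $B$. Its diagonal converges to some $a(x)$, with error $O(\sqrt{y_l})$. Put $b(x)=g(x,y_0)a(x)$. The matrices $C_l=y_l^{-\rho}b(x)^{-1}g(x,y_l)\in B$ have diagonal $1+O(\sqrt{y_l})$ and satisfy
$$C_{l+1}=2^\rho C_l2^{-\rho}(1+O(\sqrt{y_l})).$$
The conjugation multiplies the entries above the diagonal by at most $1/2$, which is less than $1/\sqrt2$. Thus $C_l=1+O(\sqrt{y_l})$, and $g=b(x)y^\rho(1+O(\sqrt y))$.

Take $y=|x'-x|$ in (7) and use the $LU$ decomposition. We find that $b(x)^{-1}b(x')$ is the product of a lower unipotent matrix
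$$1+(x'-x)f_0+O(y^{3/2})$$
and an upper triangular matrix with diagonal $1+O(\sqrt y)$. The first factor shows that $F$ is $C^1$, with derivative given by $f_0$ in the frame $b$.

Let $\Gamma$ be the lift of $F$ which is orthonormal for a smooth equivariant metric, and let $t$ be the diagonal of $\Gamma^{-1}b$. The second factor shows that $t\in C^{1/2}$. The strictly lower part of $A=\Gamma^{-1}\Gamma'$ is $tf_0t^{-1}$, and its symmetric part is Lipschitz. Hence $A\in\mathcal A_M$, and $g$ is equivalent to $\Gamma ty^\rho$. All the estimates and limits are uniform in families. ∎

A pole *of a harmonic bundle* is an orthonormal frame near the boundary which, written in a flat trivialization, is a pole. A periodic holomorphic Kostant frame near the boundary is *adapted* if, in this frame,
$$\varphi=f+\sum_{j=1}^nb_jf_+^j,\qquad b_j=O(y^{-j-1/2}), \tag{8}$$
and $\operatorname{dist}(h,h_0)=O(\sqrt y)$.

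**Lemma 5.2.** *For a harmonic bundle with monodromy similar to $M$, equivalence classes of poles correspond bijectively to germs of adapted Kostant frames. The correspondence preserves continuous families with uniform constants.*

**Proof:** Work on a hyperbolic disc of fixed radius about a point $w_1$ of small height $y_1$. Multiply holomorphic frames by the constant matrix $y_1^\rho$, and $\varphi$ by $y_1$. This preserves $S$ and makes the model independent of $w_1$. Condition (8) now says that the Higgs field is $f+O(\sqrt{y_1})$.

Suppose that $k$ is adapted. By interior regularity, $h$ and $h_0$ are $O(\sqrt{y_1})$-close in $C^2$. The map $(h^{-1}h_0)^{1/2}$ is an isometry from the model to $E$. It preserves $Q$, hence also the real forms, and it matches the flat connections up to $O(\sqrt{y_1})$. Parallel transport shows that the image of $g_0$ satisfies (7).

Conversely, suppose that $g$ is a pole. In the flat frame $g(w_1)g_0(w_1)^{-1}$, the metric is $O(\sqrt{y_1})$-close to that of the model in $C^0$, hence in $C^3$. The $\bar\partial$-operators and the Higgs fields are therefore equally close. On a smaller disc, a complex orthogonal gauge transformation $1+O(\sqrt{y_1})$ makes the $\bar\partial$-operators equal. Since $K\times S\to\mathfrak p$ is étale at $(1,f)$, a holomorphic gauge transformation of the same size then puts $\varphi$ in $S$.

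At each point, the resulting frame is the only Kostant frame close to the holomorphic frame of the model transported by $gg_0^{-1}$. These local frames therefore glue to a periodic adapted frame, which is continuous in families. The two constructions are inverse to each other. ∎

## 6. Proof of Theorem 1

**Lemma 6.1.** *Each curve in $\mathcal C_M$ comes from a unique regular harmonic bundle with a pole. Families of curves give families of harmonic bundles with poles.*

**Proof:** Let $g$ be a pole for the curve. Take a periodic net of points $w_i$ near the boundary, and a partition of unity on hyperbolic unit discs about them, with bounded derivatives. On the disc about $w_i$ use the model metric in the flat frame $g(w_i)g_0(w_i)^{-1}$. By (7), these harmonic metrics differ on overlaps by $O(\sqrt y)$ in hyperbolic $C^2$ norm. Their average, normalized to determinant $1$, has $\mathcal E=O(y^{-3/2})$.

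Near the puncture use the coordinates (4), and declare the frame $e^{xR/2\pi}y^H$ orthonormal. Writing $R=R_s+R_n$ for the Jordan decomposition, the connection form is
$$\frac1{2\pi}\Big(R_s+\frac{R_n}y\Big)dx+\frac Hy\,dy .$$
The matrix $R_s$ is symmetric and commutes with $R_n$, with its transpose and with $H$. Hence $\mathcal E=O(y^{-2})$. Patch the two metrics and apply Lemma 4.1. Orthonormalizing $g$ gives an equivalent pole of the harmonic bundle so obtained.

Flat sections grow at most polynomially in $y$. The harmonic map sends Euclidean unit discs into balls of radius $O(\log y)$, so Cheng's gradient estimate [Ch] gives $|\varphi|=O(\log y)$. The holomorphic functions $\operatorname{tr}\varphi^j$ are therefore bounded near $z=0$, and the bundle is regular.

Two regular solutions are at distance $o(y)$ near the puncture. Uniqueness and the claim about families now follow from Lemma 4.1. ∎

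**Lemma 6.2.** *Let $(E,Q,\varphi)$ have a Kostant frame satisfying (8) near the boundary, and a trivialization of the form (2) near the puncture. There is a unique harmonic metric for which the first is adapted and the second is good. It is regular. It depends continuously on the data when the constants are uniform.*

**Proof:** Near the boundary take $h_0$. By (8), $\mathcal E(h_0)=O(y^{-3/2})$. Near the puncture take $y^{-2H}$ in the coordinates (4). This metric is compatible with $Q$ and invariant under $u$. Its curvature and $[R,R^*]$ are $O(y^{-2})$, while $\varphi$ approaches its limit exponentially. Patch in the symmetric space $K/O_N$, and apply Lemma 4.1 and Proposition 4.2(b). ∎

**Proof of Theorem 1:** A disc satisfies the hypotheses of Lemma 6.2, with bounded $b_j$. Lemmas 5.2 and 5.1 then define a map $\iota:\mathcal H\to\mathcal C_M$ which preserves families.

Consider any family $F_p$ in $\mathcal C_M$. By Lemmas 6.1, 5.2 and 4.3 it gives triples $(E,Q,\varphi)$ with adapted Kostant frames and, locally in $p$, good frames. For small $t>0$, restrict these to $\{y\ge t\}$ and translate down by $t$. This defines $\xi_{p,t}\in\mathcal H$, continuous in $(p,t)$.

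The bounds (8) survive the translation uniformly, including at $t=0$. At $t=0$, the solution of Lemma 6.2 is the original harmonic metric, by uniqueness. Hence $\iota(\xi_{p,t})$ for $t>0$, together with $F_p$ for $t=0$, is a family in $\mathcal C_M$.

If $F_p=\iota(\xi_p)$ on a subpolyhedron, then $\xi_{p,t}$ is the translate of $\xi_p$ there, and it tends to $\xi_p$ in $\mathcal H$. So all relative homotopy groups of $\iota$ vanish. Lemma 2.1 completes the proof. ∎

## 7. Discs with polynomial traces

Let $W$ be the algebra of absolutely convergent power series on $|z|\le1$. Let $\mathfrak k^+$ and $\mathfrak p^+$ be the spaces of series as in (2), with values in $\mathfrak k$ and $\mathfrak p$ and with arbitrary constant term. They are free $W$-modules. Recall from the theory of Toeplitz operators that a finite complex of free $W$-modules of finite rank is Fredholm if it is exact at each point of $|z|=1$.

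Define $q=(q_2,\dots,q_N):\mathcal H\to W^n$ by $q_j=\operatorname{tr}\varphi^j$. From now on $m$ is a positive even integer. Let $\Pi_m\subset W^n$ consist of the polynomials with $\deg q_j<jm$, and let $\omega$ be the coefficient of $z^{Nm-1}$ in $q_N$. Put
$$\mathcal H_m=q^{-1}(\Pi_m),\qquad \mathcal W_m=\{\xi\in\mathcal H_m:\operatorname{Re}\omega>0\}.$$
Let $\mathcal H_m^\circ\subset\mathcal H_m$ be the open set where $q \bmod \Pi_m$ is a submersion. The complex
$$\mathfrak k^+\xrightarrow{[\,\cdot\,,\varphi]}\mathfrak p^+\xrightarrow{dq}W^n$$
is exact on the circle, by the étale property. Hence $\mathcal H^\circ_m$ is a complex manifold of finite dimension.

**Lemma 7.1.** *Let $O\subset\mathcal H$ be open, and let $\xi$ be a map from a compact polyhedron to $O$. For all large $m$:*

*(a) $q\bmod\Pi_m$ is a submersion along the image of $\xi$;*

*(b) $\xi$ is homotopic in $O$ to a map into $\mathcal H_m$, relative to $\xi^{-1}(\mathcal H_m)$;*

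*(c) $\xi$ is homotopic in $O$ to a map into $\mathcal W_m$.*

**Proof:** On variations of $\varphi$ vanishing at the puncture, $dq$ is a matrix over $W$ which has rank $n$ on the circle. Let $D_i$ be its maximal minors. Approximating $z^l\bar D_i$ by polynomials, for large $l$, gives an element $a$ of the ideal of the $D_i$ with no zeros on the circle. The image of $dq$ contains $aW^n$, which has a finite dimensional complement spanned by polynomials. Compactness gives (a) for some $m_0$, and so for all larger $m$.

Patch right inverses of $dq\bmod\Pi_{m_0}$ by a partition of unity. By the implicit function theorem with parameters, any uniformly small change of $q\circ\xi$ modulo $\Pi_{m_0}$ is realized by a small homotopy of $\xi$. This homotopy is stationary where the change is zero. For (b), replace $q\circ\xi$ by its truncation in $\Pi_m$. For (c), also add $\epsilon z^{Nm-1}$ to $q_N$, where $\epsilon>0$ is small and independent of $m$. ∎

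In particular, the homology of a pair of open subsets of $\mathcal H$ is the direct limit of the homology of their intersections with $\mathcal H_m$.

## 8. Hessenberg discs

Call a disc *Hessenberg* if the line $\mathbb Cv$ extends holomorphically inside. Precisely, some nonzero bounded holomorphic section with a multiplier should be proportional to $v$ on the boundary.

For such a disc, the flag spanned by $v,\varphi v,\dots$ extends holomorphically and has a limit at the puncture. The bundle of $Q$-standard frames adapted to this flag is trivial. So we may change the trivialization, by a bounded holomorphic $K$-valued function, to make $u$ diagonal, $\varphi$ Hessenberg and $k$ upper triangular.

Let $t_i$ be the diagonal entries of $k$, and let $2\pi\nu_i$ be the change in the argument of $t_i$ over a period. Then $u=u_\nu$. By scalar Wiener–Hopf factorization we can arrange that $z^{-\nu_i}t_i$ extends without zeros to $|z|\ge1$ and equals $1$ at infinity. The subdiagonal entries $\alpha_i=t_{i+1}/t_i$ of $\varphi$ are bounded and holomorphic inside. Hence $\delta_i=\nu_{i+1}-\nu_i\ge0$, and
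$$\alpha_i=z^{\delta_i-\lfloor\delta_i\rfloor}\times\big(\text{a monic polynomial of degree }\lfloor\delta_i\rfloor\text{ with roots in }|z|<1\big). \tag{9}$$

Thus $\nu$ is an exponent. Let $Y_\nu\subset\mathcal H$ be the set of Hessenberg discs of exponent $\nu$. The $\alpha_i$ determine the $t_i$, because $t_it_{N+1-i}=1$, and then $v=t_1e_1$. We conclude that $Y_\nu$ is the set of Hessenberg $\varphi$ which satisfy (9) and have their value at the puncture in $Z_\nu$, modulo upper unipotent holomorphic gauge transformations.

Put $\sigma_i(\nu)=-(\nu_1+\dots+\nu_i)$ for $i\le N/2$. Only finitely many exponents have $\sigma_1\le C$. Enumerate the exponents in the lexicographic order of $(\sigma_1,\sigma_2,\dots)$, and put
$$O_j=\mathcal H\smallsetminus(Y_{\nu^0}\cup\dots\cup Y_{\nu^{j-1}}).$$

**Lemma 8.1.** *The complement of $O_j$ is closed, and it meets each $\mathcal H^\circ_m$ in an analytic subset. The above description of $Y_\nu$ is a homeomorphism.*

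**Proof:** Consider scalar functions $s$, holomorphic for $|z|>1$ and $O(|z|^C)$ at infinity, whose factor of periodicity is a product of $i$ eigenvalues of $u$. Let $J_i(C)$ be the set of discs for which there is such an $s\ne0$ with $s\,ke_1\wedge\dots\wedge ke_i$ extending to a bounded holomorphic function inside.

This condition says that one of finitely many Toeplitz operators has a kernel. These operators depend holomorphically on the disc. They are left invertible modulo compact operators, since their symbols do not vanish. Hence $J_i(C)$ is closed and analytic.

The set $J_1(C)$ consists of Hessenberg discs. On $Y_\nu$, the condition defining $J_i(C)$ says that $s\,t_1\cdots t_i$ is bounded inside and $O(|z|^{C-\sigma_i(\nu)})$ outside. This is possible exactly when $\sigma_i(\nu)\le C$. The complement of $O_j$ is therefore a finite union of finite intersections of sets $J_i(C)$.

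For $C=\sigma_i(\nu)$, the kernel is one dimensional throughout $Y_\nu$. It thus varies continuously, and so does the extended flag. This proves the last claim. ∎

**Proposition 8.2.** *For $\nu=\nu^j$ and all large $m$ we have $Y_\nu\cap\mathcal H_m\subset\mathcal H^\circ_m$ and*
$$H_\ell(O_j,O_{j+1})\cong H_\ell(O_j\cap\mathcal H_m,\,O_{j+1}\cap\mathcal H_m)\cong H_c^{2d(\nu)-\ell}(Z_\nu).$$

**Proof:** Write $\varphi=\alpha+\beta_0+\dots+\beta_n$, with $\alpha\in\mathfrak p_{-1}^+$ and $\beta_i\in\mathfrak p_i^+$. For $i\ge1$,
$$q_{i+1}=(i+1)\operatorname{tr}(\alpha^i\beta_i)+\big(\text{terms in }\alpha,\beta_0,\dots,\beta_{i-1}\big).$$
The graded pieces of the complex $\mathfrak k^+\to\mathfrak p^+\to W^n/\Pi_m$ are therefore
$$\mathfrak k^+_{i+1}\xrightarrow{[\,\cdot\,,\alpha]}\mathfrak p_i^+\xrightarrow{\operatorname{tr}(\alpha^i\,\cdot\,)}W/\{\deg<(i+1)m\}, \tag{10}$$
where the last term is present only for $i\ge1$.

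On the circle $\alpha$ is conjugate to $f$ by a diagonal element of $K$. By (5), the complex (10) is Fredholm and its first map is injective. Before division by polynomials, the image of the second map contains $z^s\alpha_1\cdots\alpha_iW$ for some $s\in(0,1]$, even if we use only elements vanishing at the puncture. By (9), the second map is thus onto for $m\ge m_0(\nu)$. This proves the inclusion.

Let $n_i$ be the dimension of the middle cohomology of (10). Prescribing the orbit of the value at the puncture imposes $\kappa$ conditions. So near $Y_\nu$ the manifold $\mathcal H_m$ has dimension $D=\sum n_i-\kappa$.

For $i\le-1$, $n_i$ is the number of zeros of the determinant of the first map in (10). Give the matrix entry $(a,N+1-b)$ the weight $\nu_a+\nu_b$. By the argument principle, $n_i$ is the sum of the integer parts of the weights of $\mathfrak p_i$, minus the same sum for $\mathfrak k_{i+1}$. The independent entries are indexed by $a\le b$ in $\mathfrak p$ and by $a<b$ in $\mathfrak k$. Hence $n_{-1}$ is the dimension of the space of all $\alpha$, and
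$$\sum_{i\le-2}n_i=\sum_{a\le b,\ a+b\ge N+3}\lfloor\nu_a+\nu_b\rfloor-\sum_{a<b,\ a+b\ge N+2}\lfloor\nu_a+\nu_b\rfloor=c(\nu).$$

Let $\mathcal B$ be the space of pairs $(\alpha,X)$, where $X\in Z_\nu$ has as its subdiagonal the value of $\alpha$ at the puncture. The Schur–Cohn recursion parametrizes monic polynomials with roots in the open unit disc by a polydisc, with the constant term as one coordinate. Thus $\mathcal B$ is the product of a polydisc and the part of $Z_\nu$ where
$$\|X\|:=\max_{\delta_i>0}|X_{i+1,i}|^{1/\delta_i}<1 .$$
Conjugation by $\operatorname{diag}(t^{\nu_i})$, $t>0$, preserves $Z_\nu$ and multiplies $\|X\|$ by $t$. So this part is homeomorphic to $Z_\nu$.

Define $Y^\sharp$ like $Y_\nu$, but divide only by gauge transformations equal to $1$ at the puncture. It is a principal bundle over $Y_\nu$, whose group is a complex unipotent group. Choose $\beta_0,\beta_1,\dots$ in turn, using (10) for elements vanishing at the puncture. This exhibits
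$$Y^\sharp\to\mathcal B\times W^n/\Pi_{m_0}$$
as a tower of complex affine bundles of finite rank. The part over $Y_\nu\cap\mathcal H_m$ is the inverse image of $\mathcal B\times\Pi_m/\Pi_{m_0}$. Integration along the fibres gives
$$H_c^*(Y_\nu\cap\mathcal H_m)\cong H_c^{*-2D'}(Z_\nu),\qquad D'=\sum_{i\ge-1}n_i-\dim V_\nu .$$
By excision and Poincaré duality, the middle group in the statement is $H_c^{2D-\ell}(Y_\nu\cap\mathcal H_m)$. Since $D-D'=d(\nu)$, we have the second isomorphism.

For $m'>m$, the manifold $\mathcal H_m$ is, near $Y_\nu$, the zero set of the submersion $\mathcal H_{m'}\to\Pi_{m'}/\Pi_m$. Under duality, the inclusion induces multiplication by the Thom class of this map. In our tower the map is a projection onto a vector space factor of the base, so this multiplication is an isomorphism. Lemma 7.1 now gives the first isomorphism. ∎

## 9. The remaining discs

We close up a disc to a bundle on the Riemann sphere and estimate the codimensions of the splitting types, in the manner of Atiyah and Bott [AB].

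For $k\in\Lambda$, let $E_m$ be the orthogonal bundle obtained by declaring $kz^{-m\rho}$ to be a holomorphic frame on $|z|\ge1$, infinity included. It is parabolic at the puncture, where local sections are the bounded ones. Birkhoff factorization relative to a parahoric subgroup [PS, Chapter 8] gives
$$kz^{-m\rho}=g_+z^\lambda g_-,\qquad\lambda_1\ge\dots\ge\lambda_N,\quad\lambda_i+\lambda_{N+1-i}=0 .$$
Here $g_+$ and $g_-$ are bounded, holomorphic and $K$-valued, inside and outside the circle respectively. The numbers $e^{2\pi i\lambda_j}$ are the eigenvalues of $u$.

The bundles $\mathfrak k(E_m)$ and $\mathfrak p(E_m)$ are sums of line bundles of degrees $\lfloor\lambda_i+\lambda_j\rfloor$. The sums run over $i<j$ and over $i\le j$ respectively, with one trivial summand removed from the second. The stratum of type $\lambda$ in $\mathcal F$ has codimension $h^1(\mathfrak k(E_m))$. Since $N\ge3$ we have $\lambda_2\ge0$, so this codimension is at least $\lambda_1-1$.

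Call $\lambda$ *low* if $2\lambda_1\le m-2$. This is an open condition, and the connectivity of the inclusion $\mathcal F^{\rm low}\subset\mathcal F$ tends to infinity with $m$.

Let $\tilde X_m$ be the space of $\mathcal G$-classes of pairs $(\varphi,k)$, with $\varphi$ as in (2) and $k\in\Lambda$, such that
$$\psi=z^{-m}\,z^{m\rho}k^{-1}\varphi\,kz^{-m\rho}$$
extends holomorphically to $|z|>1$, with $\psi(\infty)=f$ and $\operatorname{Re}\omega>0$. Then $\mathcal W_m\subset\tilde X_m$ is the subset where $\psi$ takes values in $S$.

Let $X_m$ be the quotient of $\tilde X_m$ by changes of the outer frame which equal $1$ at infinity. Its points consist of a bundle $E_m$, a section $\varphi$ of $\mathfrak p(E_m)(m)$, and a frame at infinity.

At infinity the characteristic polynomial of $\psi$ is an Eisenstein polynomial in $1/z$, so it is irreducible. This has two consequences.

- The gaps $\lambda_i-\lambda_{i+1}$ are at most $m$. Otherwise $\varphi$ would preserve a subbundle.
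- A holomorphic endomorphism of $E_m$ which commutes with $\varphi$ and vanishes at infinity is zero. Indeed, its characteristic polynomial is constant, so it is a nilpotent element of a field.

In particular the points of $X_m$ have no automorphisms, and $\tilde X_m\to X_m$ is a principal bundle with contractible group.

**Lemma 9.1.** *The map $\mathcal W_m\to X_m$ is an open embedding, and $\Theta:\mathcal W_m^{\rm low}\to\mathcal F^{\rm low}$ is a weak homotopy equivalence.*

**Proof:** By the étale property, the frame at infinity extends uniquely to a germ of frame in which $\psi\in S$. The set $\mathcal W_m$ corresponds to the open condition that this germ extends to $|z|\ge1$.

Pull back by $z\mapsto rz$, $r\ge1$, and restore $\psi(\infty)=f$ by a positive diagonal change of frame. This semiflow on $X_m$ preserves $\lambda$ and $\mathcal W_m$, and it eventually carries each compact set into $\mathcal W_m$. Hence $\mathcal W_m^{\rm low}\to X_m^{\rm low}$ is an equivalence, and so is $\mathcal W_m^{\rm low}\to\tilde X_m^{\rm low}$.

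For low $\lambda$, all summands of $\mathfrak p(E_m)(m)$ have degree at least $2$. The value of $\varphi$ at the puncture and the $1$-jet of $\psi$ at infinity can then be prescribed independently. Given $\psi(\infty)=f$, the number $\omega$ is a nonzero linear function of the derivative of $\psi$ there. Thus $\tilde X^{\rm low}_m\to\mathcal F^{\rm low}$ is a bundle of open half-spaces. ∎

Let $T_m(C)\subset\mathcal H$ be the closed set where $\lambda_1\ge mn/2-C$.

**Lemma 9.2.** *The space $\mathcal W_m$ is a manifold. Outside $T_m(C)$, its strata which are not low have codimension at least $\min(C,m/2-1)-C_N$, where $C_N$ depends only on $N$.*

**Proof:** Fix a frame at the puncture. Deformations are then governed by the complex $\mathfrak k(E_m)\to\mathfrak p(E_m)(m)$, restricted to sections vanishing at the puncture and at infinity (compare [BR]). By Serre duality, the obstruction space is dual to the space of sections of $\mathfrak p(E_m)(-m)$ which commute with $\varphi$. We have seen that this space is zero. So $X_m$ is smooth, of dimension
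$$\chi(\mathfrak p(E_m)(m))-\chi(\mathfrak k(E_m))-n-\kappa .$$

The stabilizer of $f$ in $K$ is finite. The stratum of type $\lambda$ therefore has dimension at most $h^0(\mathfrak p(E_m)(m))-h^0(\mathfrak k(E_m))$. Its codimension is at least $\Phi-C_N$, where
$$\Phi=\sum_{i<j}(\lambda_i+\lambda_j)_+-\sum_{i\le j}(\lambda_i+\lambda_j-m)_+ .$$

The terms with $j=N$ in the second sum vanish. Match each other term $(i,j)$ with the term $(i,j+1)$ of the first sum. The gaps $\theta_j=\lambda_j-\lambda_{j+1}$ are at most $m$, so all the differences are nonnegative. Keeping only those with $i=1$, we get
$$\Phi\ge\sum_{j=1}^{n-1}\min(m-\theta_j,\ \theta_{j+1}+\dots+\theta_n).$$

Suppose that $\lambda$ is not low and $\Phi\le m/2-1$. We have $\theta_2+\dots+\theta_n\ge\lambda_1>m/2-1$, so the first term forces $\theta_n=\theta_1>m/2$. Each minimum is then $m-\theta_j$. Outside $T_m(C)$ this gives
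$$2\Phi\ge\sum_{j=1}^n(m-\theta_j)=mn-2\lambda_1>2C. \qquad∎$$

**Lemma 9.3.** *The sets $T_m(C)$ decrease with $m$, and their intersection is $J_1(C)=\bigcup_{\sigma_1(\nu)\le C}Y_\nu$.*

**Proof:** A disc lies in $T_m(C)$ exactly when there is a nonzero bounded holomorphic section with boundary value $\sum s_i\,ke_i$, where the $s_i$ are holomorphic outside and
$$s_i=O\big(|z|^{C-(i-1)m}\big).$$
The factor of periodicity may be taken among the eigenvalues of $u$. For each such factor, these sections form finite dimensional spaces which decrease with $m$. Their intersection consists of the sections with $s_2=\dots=s_N=0$. ∎

**Proposition 9.4.** *For each $\ell$, the map $\Theta:O_j\to\mathcal F$ is $\ell$-connected for all large $j$.*

**Proof:** Take $C>C_N+\ell+1$, and take $j$ so large that $O_j$ misses $J_1(C)$. Put
$$U_m=(\mathcal W_m\cap O_j)\smallsetminus T_m(C).$$
On $T_m(C)$ and on the complement of $O_j$ we have $\lambda_1\ge mn/2-\text{const}$. Since $n\ge2$, the open set $U_m\subset\mathcal W_m$ contains $\mathcal W_m^{\rm low}$ for large $m$. By Lemmas 9.1 and 9.2 and general position, $\Theta|_{U_m}$ is then $(\ell+1)$-connected.

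By Lemma 9.3, a compact subset of $O_j$ misses some $T_{m_1}(C)$. Apply Lemma 7.1(c) in the open set $O_j\smallsetminus T_{m_1}(C)$. Every map from a compact polyhedron to $O_j$ is thus homotopic in $O_j$ to a map into $U_m$, for all large $m$.

A sphere in $O_j$ of dimension at most $\ell$ which is null-homotopic in $\mathcal F$ can therefore be moved into $U_m$ and contracted there. Every component of $O_j$ meets $U_m$ for large $m$, so surjectivity on homotopy groups also follows. ∎

## 10. Proof of Theorems 2 and 3 and final remarks

**Proof of Theorem 2:** Combine Lemmas 3.1 and 8.1 with Propositions 8.2 and 9.4. ∎

**Proof of Theorem 3:** We first determine $Z_\nu$. A matrix $X\in Z_\nu$ splits into blocks according to the eigenvalues of $u_\nu$. The blocks for non-real eigenvalues have size one and are determined by $M$.

The blocks for $1$ and $-1$ are symmetric Hessenberg matrices with simple spectrum. An eigenvector for a simple eigenvalue of a symmetric matrix is not isotropic. So these blocks have no nonzero invariant isotropic subspace, and none of their subdiagonal entries vanishes. The indices of each block must then form an interval symmetric about the centre. This forces $\nu$ to be admissible.

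For admissible $\nu$, the $b(\nu)$ free subdiagonal entries give a map $Z_\nu\to(\mathbb C^*)^{b(\nu)}$. By (5), applied to the central block, this map is a tower of affine bundles. In particular $Z_\nu$ is smooth, of codimension $N-\mu-1=\kappa$ in $V_\nu$. Theorem 2(b) and Poincaré duality give, for $\nu=\nu^j$,
$$H_\ell(O_j,O_{j+1})\cong H_{\ell-2c(\nu)}\big((\mathbb S^1)^{b(\nu)}\big).$$
These groups are free. It remains to prove that $H_\ell(O_j)\to H_\ell(\mathcal H)$ is injective for every $j$, since the long exact sequences then split.

Let $a\in H_\ell(O_j)$ vanish in $\mathcal H$. We claim that its image in $H_\ell(O_j,O_{j+1})$ is zero, and we may assume that $\nu=\nu^j$ is admissible. By Lemma 7.1, for large $m$ the class $a$ is represented by a cycle in $O_j\cap\mathcal H_m^\circ$ which bounds in $\mathcal H_m^\circ$.

Put $Y=Y_\nu\cap\mathcal H_m$. This is a complex submanifold, because $Z_\nu$ is smooth and the first maps in (10) are injective. Let
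$$\eta:Y\to(\mathbb C^*)^{b(\nu)}$$
record the free subdiagonal entries at the puncture. By the proof of Proposition 8.2, $\eta$ is a homotopy equivalence. By Lemma 8.1, the closure $\bar Y\subset\mathcal H_m^\circ$ and the difference $\bar Y\smallsetminus Y$ are analytic. Choose a resolution $\tilde Y\to\bar Y$ which is an isomorphism over $Y$.

We show that $\eta$ extends to $\tilde Y$. Its coordinates have modulus less than $1$. For all discs near a given one, and for some $\epsilon>0$, the matrix $\varphi$ has at least $N-2\mu$ simple eigenvalues on $|z|<\epsilon$, because $R$ does. Invariant isotropic subspaces there have dimension at most $\mu$. Hence $\alpha_i$ has no zero in $|z|<\epsilon$ when $\mu<i\le N/2$. By (9), its value at the puncture has modulus at least $\epsilon^{\delta_i}$. The Riemann extension theorem now extends $\eta$ to a map $\tilde Y\to(\mathbb C^*)^{b(\nu)}$.

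It follows that $H_*(Y)\to H_*(\tilde Y)$ is injective. By duality, so is $H_c^*(Y)\to H_c^*(\tilde Y)$. The map $\tilde Y\to\mathcal H_m^\circ$ is proper, and the inverse image of $O_j$ is $Y$. We obtain a commutative square
$$\begin{array}{ccc}
H_c^{2D-\ell}(O_j\cap\mathcal H_m^\circ)&\longrightarrow&H_c^{2D-\ell}(Y)\\
\downarrow&&\downarrow\\
H_c^{2D-\ell}(\mathcal H_m^\circ)&\longrightarrow&H_c^{2D-\ell}(\tilde Y).
\end{array}$$
The left arrow kills the dual of $a$, and the right arrow is injective. The top arrow is dual to the map to relative homology. This proves the claim.

Thus $a$ comes from a class in $H_\ell(O_{j+1})$, which again vanishes in $\mathcal H$. Repeat the argument until $\Theta$ is injective on $H_\ell(O_{j'})$. Since $\Theta$ is defined on all of $\mathcal H$, the lifted class is zero. Hence $a=0$. ∎

**Proof of Corollary 1.1:** Here $u=1$ and every exponent is admissible. The gaps $\delta_1,\dots,\delta_{n/2}$ are arbitrary nonnegative integers, and $c(\nu)=\sum(2j-1)\delta_j$. The sum in Theorem 3 therefore has Poincaré series
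$$\prod_{j=1}^{n/2}\Big(1+\frac{(1+t)\,t^{4j-2}}{1-t^{4j-2}}\Big)=\prod_{j=1}^{n/2}\frac{1+t^{4j-1}}{1-t^{4j-2}} .$$
By the proof of Lemma 3.1, $\mathcal S_M$ is equivalent to the free loop space of $O_N$ divided by the diagonal sign matrices. It has two components. Translations by $SO_N$ are homotopic to the identity, so each component has the rational homology of the free loop space of $\operatorname{Spin}_N$. The series of that space is the same product. ∎

Two questions remain open. For non-generic $M$ we have not computed the differentials in the spectral sequence of Theorem 2; they vanish whenever its first page lies in even degrees. We also expect $\Theta$ to correspond to the natural inclusion $\mathcal P_M\subset\mathcal S_M$, but we have neither proved nor used this.
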